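\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[lemma]{Remark}
\newtheorem{ex}[lemma]{Example}
\newtheorem{ass}[lemma]{Assumption}
\numberwithin{equation}{section}

\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Id}{Id}
\newcommand{\M}{\mathcal M}
\newcommand{\En}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title[Contraction semigroups on a single noncommutative $L^p$-space]
{Functional calculus and maximal regularity on a single noncommutative $L^p$-space}
\author{Claude}
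\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study strongly continuous semigroups $(e^{-tA})_{t\ge0}$ on $L^p(\M)$, where $\M$ is an arbitrary von Neumann algebra and $p\in(1,\infty)$ is one fixed exponent. No positivity, symmetry or dilation is assumed, and the semigroup need not act on any other $L^q(\M)$. We prove that if the semigroup is completely contractive, then $A$ has a completely bounded $H^\infty$-calculus on every sector of half-angle larger than $\frac\pi2$; contractivity on $2\times2$ matrices already yields a bounded calculus. If the semigroup is merely contractive, then $A$ is $R$-sectorial of angle $\frac\pi2$. In particular, every analytic semigroup on $L^p(\M)$ that is contractive on some sector has maximal regularity. The constants in the two main theorems depend only on $p$ and on the angle. The proofs rest on a two-sided estimate for the Taylor remainder of $\|\cdot\|_p^p$ and on an operator inequality for pencils of Hankel matrices.
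\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the following problem: what does contractivity of a semigroup on a noncommutative $L^p$-space, for one value of $p$, imply about its generator? We look at two properties of the generator, the boundedness of its holomorphic functional calculus and the maximal regularity of the associated Cauchy problem.

Let $-A$ generate a bounded, strongly continuous semigroup $(T_t)_{t\ge0}$ on a Banach space $X$, and write $\Sigma_\theta:=\{z\ne0:|\arg z|<\theta\}$. The operator $A$ has a \emph{bounded $H^\infty(\Sigma_\theta)$-calculus} if
\begin{equation}\label{eq:calculus}
\|f(A)\|\le C\|f\|_\infty\qquad\hbox{for all }f\in H^\infty_0(\Sigma_\theta),
\end{equation}
where $H^\infty_0(\Sigma_\theta)$ consists of the bounded holomorphic functions with polynomial decay at $0$ and $\infty$. It has \emph{maximal regularity} if for all $\nu\in(1,\infty)$ and $F\in L^\nu(\R_+;X)$ the mild solution of
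\[
u'(t)+Au(t)=F(t),\quad t>0,\qquad u(0)=0,
\]
satisfies $\|Au\|_{L^\nu(\R_+;X)}\le C_\nu\|F\|_{L^\nu(\R_+;X)}$.

For contraction semigroups on Hilbert spaces, \eqref{eq:calculus} with $\theta>\frac\pi2$ is a form of von Neumann's inequality. On Lebesgue spaces, the work in \cite{CW77,Cow83,Duo90,HP98,Wei01b} has led to the following result.

\begin{theorem}[Coifman--Weiss, Cowling, Duong, Hieber--Pr\"uss, Weis]\label{thm:classical}
Let $1<p<\infty$ and let $-A$ generate a strongly continuous semigroup of positive contractions on $L^p(\Omega)$. Then $A$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta\in(\frac\pi2,\pi)$. If the semigroup is also bounded analytic, then $A$ has maximal regularity.
\end{theorem}

The calculus is obtained by dilating the semigroup to a group of isometries \cite{Fen97} and transferring the estimate from the translation group. The role of the hypotheses, and the open problems around them, are surveyed in \cite{Fac15}. Sharper results are available for semigroups that are contractive on the whole $L^p$-scale, see \cite{CD17} and the recent papers \cite{EGH26,He26}.

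The corresponding theory on the space $L^p(\M)$ over a von Neumann algebra $\M$ was founded by Junge, Le Merdy and Xu \cite{JLX06}. They introduced the completely bounded $H^\infty$-calculus, linked the calculus to noncommutative square functions, and asked for its boundedness already in the case of symmetric semigroups that are contractive for all $p$. They proved it for several families of examples, and they obtained $R$-sectoriality whenever such a semigroup is positive. Later results use Markov dilations at the level of the algebra $\M$, see \cite{Arh19} and the references therein. For a single exponent the classical route is closed: Junge and Le Merdy \cite{JL07} showed that for $p\ne2$ even a completely positive contraction of a Schatten class may have no isometric dilation on a noncommutative $L^p$-space. As far as we know, the literature leaves open whether Theorem~\ref{thm:classical} has a counterpart for complete contractions, the natural morphisms of $L^p(\M)$.

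We show that it does. An operator $T$ on $L^p(\M)$ is called \emph{$n$-contractive} if its entrywise action $\Id_n\otimes T$ on $L^p(M_n(\M))$ is contractive, and \emph{completely contractive} if this holds for all $n$. For every $\M$ and every $p\in(1,\infty)$ we prove that
\begin{itemize}
\item each $2$-contractive semigroup on $L^p(\M)$ satisfies \eqref{eq:calculus} for all $\theta>\frac\pi2$, and each completely contractive one has a completely bounded calculus (Theorem~\ref{thm:calculus});
\item each contractive semigroup on $L^p(\M)$ has a negative generator that is $R$-sectorial of angle $\frac\pi2$ (Theorem~\ref{thm:rsect}), so that contractivity on a sector implies maximal regularity (Corollary~\ref{cor:maxreg}).
\end{itemize}
The angle $\frac\pi2$ is optimal, as the translation group shows. The second result needs no hypothesis on matrices. We do not know whether that hypothesis can be removed from the first one, too.

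Our arguments use no dilation. We expand $\|\cdot\|_p^p$ to second order around a vector $u$. A contraction that nearly fixes $u$ then behaves like a bounded operator for a Hilbertian norm with weights $|u|^{p-2}$ and $|u^*|^{p-2}$, and the errors are paid for by the decay of the norm along the subordinated Poisson semigroup. Formulas that express this decay through Taylor remainders are known for Markov semigroups as Hardy--Stein identities \cite{Ste70,BBL16}, and monotonicity of convex functionals along the flow is also the basis of \cite{CD17}. The specifically noncommutative difficulty is that the weight $|a+\lambda c|^{p-2}$ may collapse faster than any power of $\lambda$ (Example~\ref{ex:collapse}), so that the weights belonging to different vectors cannot be compared. We overcome it by passing to the matrices $\left(\begin{smallmatrix}a&\lambda c\\ \lambda c&0\end{smallmatrix}\right)$, whose weights decay strictly more slowly than $\lambda^{-2}$. This is exactly what an absorption argument requires.

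Section~\ref{sec:geometry} contains the inequalities on $L^p(\M)$ that do not involve a semigroup. In Section~\ref{sec:dissipation} we estimate the dissipation of the norm along an arbitrary contraction semigroup. The functional calculus is established in Section~\ref{sec:calculus}, and $R$-sectoriality in Section~\ref{sec:maxreg}. The known results on which we rely are stated in the Appendix, Section~\ref{sec:app}.

\section{General setting and convexity estimates}\label{sec:geometry}

Let $\M$ be a von Neumann algebra, let $L^p(\M)$ be its Haagerup $L^p$-space, and let $\tau$ be the trace functional on $L^1(\M)$, see \cite{PX03}. If $\M$ is semifinite, these are the usual tracial spaces. The cases $p\le2$ of our theorems will follow from Hilbert space theory and duality, so we impose the following except where another range of $p$ is stated.

\begin{ass}\label{ass:p}
The exponent satisfies $2<p<\infty$. We put $r:=p-2$ and write
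\[
\frac r2=m+\gamma\qquad\hbox{with }m\in\{0,1,2,\ldots\}\hbox{ and }\gamma\in(0,1].
\]
\end{ass}

The symbols $\lesssim$ and $\approx$ hide constants that depend only on $p$ and, from Section~\ref{sec:dissipation} on, on the angles under consideration.

The function $\phi(u):=\|u\|_p^p$ is convex and continuously differentiable on $L^p(\M)$, with real derivative $\phi'(u)v=p\Real\tau(|u|^ru^*v)$. For $u,v\in L^p(\M)$ we set
\begin{align*}
D(u,v)&:=\phi(u+v)-\phi(u)-\phi'(u)v,\\
q_u(v)&:=\tau(|u|^rv^*v)+\tau(|u^*|^rvv^*),\\
\rho_u(v)&:=q_u(v)+\|v\|_p^p.
\end{align*}
These quantities are nonnegative and jointly continuous. By Proposition~\ref{prop:reduction}, an inequality between such expressions in finitely many elements of $L^p(\M)$ need only be proved when $\tau$ is a finite trace on $\M$ and all the elements are bounded. We refer to this as the \emph{finite case}.

\subsection{The Taylor remainder}

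\begin{lemma}\label{lem:taylor}
For all $u,v\in L^p(\M)$ one has $D(u,v)\approx\rho_u(v)$.
\end{lemma}

\begin{proof}
We work in the finite case. Clarkson's inequality and convexity give
\[
\phi(u+v)+\phi(u)\ge2\phi(u+\tfrac v2)+2\phi(\tfrac v2)\ge2\phi(u)+\phi'(u)v+2^{1-p}\phi(v),
\]
hence $D(u,v)\gtrsim\|v\|_p^p$. Consider next the self-adjoint matrices
\[
a:=\begin{pmatrix}0&u\\u^*&0\end{pmatrix},\qquad b:=\begin{pmatrix}0&v\\v^*&0\end{pmatrix},
\]
for which $D(a,b)=2D(u,v)$, $\tau(|a|^rb^2)=q_u(v)$ and $\|b\|_p^p=2\|v\|_p^p$. We use a joint distribution as in \cite{Con76}. Left multiplication by $a+b$ and right multiplication by $a$ are commuting self-adjoint operators on $L^2$. Let $\mu$ be their joint spectral measure at the vector $1$, so that $\tau(f(a+b)g(a))=\int f(s)g(t)\,d\mu(s,t)$. The scalar estimate
\[
|s|^p-|t|^p-p|t|^rt(s-t)\approx(|s|^r+|t|^r)(s-t)^2,\qquad s,t\in\R,
\]
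integrates to
\[
D(a,b)\approx\tau(|a+b|^rb^2)+\tau(|a|^rb^2).
\]
This completes the lower bound for $D$. For the upper bound it remains to show that
\begin{equation}\label{eq:remains}
\tau(|a+b|^rb^2)\lesssim R:=\tau(|a|^rb^2)+\|b\|_p^p.
\end{equation}
We have $\|b\|_p\le R^{1/p}$ and $\||a|^{r/2}b\|_2\le R^{1/2}$. The three lines theorem, applied to $\zeta\mapsto(|a|+\epsilon)^{r\zeta/2}b$ with $\epsilon\to0$, yields
\[
\big\||a|^\sigma b\big\|_{p/(1+\sigma)}\le R^{(1+\sigma)/p},\qquad0\le\sigma\le\tfrac r2.
\]
The operator $\eta:=(a+b)^mb$ is a sum of $2^m$ words $a^{k_1}b\cdots a^{k_j}b$ of length $m+1$. Since $m+1+\gamma=\frac p2$, H\"older's inequality gives
\[
\|\eta\|_{p/(m+1)}\le2^mR^{(m+1)/p},\qquad\big\||a|^\gamma\eta\big\|_2\le2^mR^{1/2}.
\]
Finally, $(a+b)^2\le2(a^2+b^2)$. By Proposition~\ref{prop:operator}.(1) and (3),
\begin{align*}
\tau(|a+b|^rb^2)&=\tau(\eta^*|a+b|^{2\gamma}\eta)\le2^\gamma\tau\big(\eta^*(a^2+b^2)^\gamma\eta\big)\\
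&\lesssim\big\||a|^\gamma\eta\big\|_2^2+\big\|(a^2+b^2)^\gamma-|a|^{2\gamma}\big\|_{p/(2\gamma)}\|\eta\|^2_{p/(m+1)}\\
&\lesssim R+\|b\|_p^{2\gamma}R^{2(m+1)/p}\lesssim R.
\end{align*}
This is \eqref{eq:remains}.
\end{proof}

We list the rules by which $\rho$ will be handled. The function $\rho_u$ is convex and invariant under multiplication by unimodular scalars, and
\begin{equation}\label{eq:scaling}
\lambda^2\rho_u(v)\le\rho_u(\lambda v)\le\lambda^p\rho_u(v),\qquad\lambda\ge1.
\end{equation}
Consequently $\rho_u(v+w)\lesssim\rho_u(v)+\rho_u(w)$. By Jensen's inequality, if $k$ is a complex function with $\int|k|\lesssim1$ and $v(\cdot)$ is bounded and continuous, then
\begin{equation}\label{eq:jensen}
\rho_u\Big(\int k(t)v(t)\,dt\Big)\lesssim\int|k(t)|\,\rho_u(v(t))\,dt.
\end{equation}
The identity
\[
D(u+w,v)+D(u+w,-v)=D(u,w+v)+D(u,w-v)-2D(u,w)
\]
and Lemma~\ref{lem:taylor} show that $\rho_{u+w}(v)\lesssim\rho_u(v)+\rho_u(w)$. In particular $\rho_{u'}(u'-u)\approx\rho_u(u'-u)$, and the base point can be moved in both directions:
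\begin{equation}\label{eq:base}
\rho_{u'}(v)\lesssim\rho_u(v)+\rho_u(u'-u),\qquad\rho_u(v)\lesssim\rho_{u'}(v)+\rho_u(u'-u).
\end{equation}

\subsection{Weights along a pencil}

The estimate \eqref{eq:base} is only useful for nearby base points. We shall also have to compare the weights at distant points of a line. For general lines this is impossible.

\begin{ex}\label{ex:collapse}
Let $2<p<4$. On $\C^k$, let $N$ be the shift with $Ne_1=0$ and $Ne_{j+1}=e_j$, and put $a:=\diag(1,H,\ldots,H)$, $c:=Na$ and $u:=a+\lambda c=(1+\lambda N)a$ for $\lambda>0$. As $H\to\infty$,
\[
|u|^{-2}=u^{-1}(u^{-1})^*\to(1+\lambda^2+\cdots+\lambda^{2k-2})\,e_1e_1^*.
\]
Thus all eigenvalues of $|u|$ but one tend to infinity. They do not contribute to the limit of $\langle|u|^re_1,e_1\rangle$, because $\|ue_1\|=1$ and $r<2$. Add a zero row and a zero column with index $0$, and let $v:=e_0e_1^*$. Then
\[
q_{a+\lambda c}(v)=\langle|u|^re_1,e_1\rangle\to(1+\lambda^2+\cdots+\lambda^{2k-2})^{-r/2}.
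\]
Since $k$ is arbitrary, no power of $\lambda$ bounds the rate of decay.
\end{ex}

The next lemma identifies lines on which such a collapse does not occur. Denote by $\pi_0(w):=1$, $\pi_1(w):=w$, $\pi_2(w):=w^*w$, $\pi_3(w):=ww^*w,\ldots$ the alternating words ending in $w$. Put $w^\sharp:=w$ if $m$ is even and $w^\sharp:=w^*$ if $m$ is odd. The polar decomposition shows that
\begin{equation}\label{eq:words}
|w|^r=\pi_m(w)^*\,|w^\sharp|^{2\gamma}\,\pi_m(w).
\end{equation}

\begin{lemma}\label{lem:pencil}
Let $a,c\in L^p(\M)$ and $u_\lambda:=\left(\begin{smallmatrix}a&\lambda c\\ \lambda c&0\end{smallmatrix}\right)$ for $\lambda\in\R$. Then
\[
\rho_{u_1}(v)\lesssim\Lambda^{2-2\gamma}\sum_{j=1}^{m+2}\rho_{u_{j\Lambda}}(v)\qquad\hbox{for all }\Lambda\ge1\hbox{ and }v\in L^p(M_2(\M)).
\]
\end{lemma}

\begin{proof}
We work in the finite case. Let $g_\lambda:=\diag(1,\lambda)$. Because the lower right entry vanishes, we have $u_\lambda=g_\lambda u_1g_\lambda$, and also $u_\lambda^\sharp=g_\lambda u_1^\sharp g_\lambda$. If $\lambda\ge1$, then $g_\lambda^2\ge1$ and $g_\lambda/\lambda$ is a contraction. Proposition~\ref{prop:operator}.(1) and (2) give
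\begin{equation}\label{eq:hansen}
|u_\lambda^\sharp|^{2\gamma}\ge\big(g_\lambda|u_1^\sharp|^2g_\lambda\big)^\gamma\ge\lambda^{2\gamma-2}\,g_\lambda|u_1^\sharp|^{2\gamma}g_\lambda.
\end{equation}
The function
\[
F(\lambda):=|u_1^\sharp|^\gamma\,g_\lambda\,\pi_m(u_\lambda)\,v^*,\qquad\lambda\in\R,
\]
is an $L^2$-valued polynomial of degree at most $m+1$. By \eqref{eq:words} and \eqref{eq:hansen},
\[
\|F(1)\|_2^2=\tau(|u_1|^rv^*v),\qquad\|F(\lambda)\|_2^2\le\lambda^{2-2\gamma}\tau(|u_\lambda|^rv^*v)\quad\hbox{for }\lambda\ge1.
\]
Lagrange interpolation expresses $F(1)$ as a linear combination of $F(\Lambda),\ldots,F((m+2)\Lambda)$. The coefficients are the Lagrange polynomials for the nodes $1,\ldots,m+2$, evaluated at $1/\Lambda\in(0,1]$, so they are bounded independently of $\Lambda$. Hence
\[
\tau(|u_1|^rv^*v)\lesssim\Lambda^{2-2\gamma}\sum_{j=1}^{m+2}\tau(|u_{j\Lambda}|^rv^*v).
\]
The same inequality for $a^*,c^*,v^*$ takes care of the second term of $q_{u_1}(v)$. The term $\|v\|_p^p$ does not depend on the base point.
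\end{proof}

\section{Dissipation estimates}\label{sec:dissipation}

In this section $(T_t)_{t\ge0}$ is an arbitrary strongly continuous contraction semigroup on $L^p(\M)$, its generator is $-A$ with domain $\mathsf D(A)$, and $\theta\in(\frac\pi2,\pi)$ is fixed. The facts on functional calculus used below can be found in \cite[Chapters~2 and~3]{Haa06}.

The operator $-A^{1/2}$ generates the contraction semigroup
\begin{equation}\label{eq:poisson}
P_s:=\frac{s}{2\sqrt\pi}\int_0^\infty e^{-s^2/(4t)}\,T_t\,\frac{dt}{t^{3/2}},\qquad s>0,
\end{equation}
and $A^{1/2}u=\frac1{2\sqrt\pi}\int_0^\infty(u-T_tu)\,t^{-3/2}dt$ for $u\in\mathsf D(A)$. By reflexivity, $P_s$ converges strongly as $s\to\infty$ to the projection $\Pi$ onto $\ker A$ along the closure of the range of $A$.

Consider
\begin{equation}\label{eq:dt}
d_t(u):=\phi'(u)(u-T_tu)=D(u,T_tu-u)+\big(\phi(u)-\phi(T_tu)\big).
\end{equation}
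Both terms on the right are nonnegative. For $u\in\mathsf D(A)$ we define the \emph{energy}
\[
\En(u):=\phi'(u)A^{1/2}u=\frac1{2\sqrt\pi}\int_0^\infty d_t(u)\,\frac{dt}{t^{3/2}}\ge0.
\]
The chain rule gives
\begin{equation}\label{eq:energy}
\int_0^s\En(P_\sigma u)\,d\sigma=\phi(u)-\phi(P_su),\qquad s>0.
\end{equation}

Let $\G$ be the space of holomorphic functions $g$ on $\Sigma_\theta$ that have a limit $g(0)$ at $0$ and satisfy
\[
|g(z)-g(0)|\le C|z|^{1/2},\qquad|g(z)|\le C(1+|z|)^{-2},\qquad z\in\Sigma_\theta.
\]
The least such $C$ is denoted by $\|g\|_\G$.

\begin{lemma}\label{lem:local}
Let $u\in\mathsf D(A)$, $v\in L^p(\M)$, $s>0$ and $\|g\|_\G\le1$. Then
\begin{enumerate}[(1)]
\item $\rho_u(P_su-u)\lesssim s\En(u)$;
\item $\rho_u(g(s^2A)u)\lesssim s\En(u)$, provided $g(0)=0$;
\item $\rho_u(g(s^2A)v)\lesssim\rho_u(v)+s\En(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:taylor} and \eqref{eq:dt},
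\begin{equation}\label{eq:increment}
\rho_u(T_tu-u)\lesssim d_t(u).
\end{equation}
The kernel in \eqref{eq:poisson} is a probability density bounded by $st^{-3/2}$, so (1) follows from \eqref{eq:jensen}.

Let $k(t):=\frac1{2\pi i}\int_{i\R}e^{tz}g(z)\,dz$. Then $|k|\lesssim1$, and $k(t)=0$ for $t<0$ by Cauchy's theorem. For $t>0$ we move the contour to the rays $\arg z=\pm\frac12(\theta+\frac\pi2)$. The integral of $e^{tz}$ over the new contour vanishes, so $g$ may be replaced by $g-g(0)$, and we obtain $|k(t)|\lesssim t^{-3/2}$. By Fourier inversion $g$ is the Laplace transform of $k$. Therefore
\begin{equation}\label{eq:phillips}
g(s^2A)=\int_0^\infty k(t)T_{s^2t}\,dt,\qquad\int_0^\infty k(t)\,dt=g(0),\qquad\int_0^\infty|k(t)|\,dt\lesssim1,
\end{equation}
and a change of variable gives
\begin{equation}\label{eq:kd}
\int_0^\infty|k(t)|\,d_{s^2t}(u)\,dt\lesssim s\En(u).
\end{equation}
If $g(0)=0$, then $g(s^2A)u=\int k(t)(T_{s^2t}u-u)\,dt$. Thus (2) follows from \eqref{eq:jensen}, \eqref{eq:increment} and \eqref{eq:kd}.

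To prove (3), apply the contractivity of $T_t$ to $u+v$ and to $u-v$:
\[
D(T_tu,T_tv)+D(T_tu,-T_tv)\le D(u,v)+D(u,-v)+2\big(\phi(u)-\phi(T_tu)\big).
\]
Hence $\rho_{T_tu}(T_tv)\lesssim\rho_u(v)+d_t(u)$. By \eqref{eq:base} and \eqref{eq:increment}, also $\rho_u(T_tv)\lesssim\rho_u(v)+d_t(u)$. We conclude by \eqref{eq:jensen}, \eqref{eq:phillips} and \eqref{eq:kd}.
\end{proof}

Our substitute for a square function is
\[
I(w,v):=\int_0^\infty\rho_{P_{2s}w}\big(P_{2s}v-P_{6s}v\big)\,\frac{ds}s.
\]
The first argument supplies the weights and the second one the increments.

\begin{prop}\label{prop:square}
Let $w\in\mathsf D(A)$.
\begin{enumerate}[(1)]
\item If $f\in H_0^\infty(\Sigma_\theta)$ and $\|f\|_\infty\le1$, then $I(w,w)+I(w,f(A)w)\lesssim\phi(w)$.
\item If $\Pi w=0$, then $\phi(w)\lesssim I(w,w)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $f$ be as stated or $f\equiv1$, and put $g_s(z):=(e^{-\sqrt z}-e^{-5\sqrt z})f(z/s^2)$. Since $\Real\sqrt z\ge\cos(\theta/2)|z|^{1/2}$ on $\Sigma_\theta$, we have $\|g_s\|_\G\lesssim1$ and $g_s(0)=0$. With $u:=P_sw$, the integrand of $I(w,f(A)w)$ is
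\[
\rho_{P_su}\big(g_s(s^2A)u\big)\lesssim\rho_u\big(g_s(s^2A)u\big)+\rho_u(P_su-u)\lesssim s\En(P_sw),
\]
by \eqref{eq:base} and Lemma~\ref{lem:local}. Now integrate and use \eqref{eq:energy}.

(2) Fix $s>0$ and let $\delta(u):=\phi(u)-\phi(P_{2s}u)\ge0$. As $\phi\circ P_{2s}$ is convex,
\[
\delta(u+v)\le\delta(u+v)+\delta(u-v)\le2\delta(u)+D(u,v)+D(u,-v).
\]
By Lemma~\ref{lem:taylor} and \eqref{eq:base}, the last two terms are $\lesssim\rho_{u+v}(v)$. Choose $u:=P_{6s}w$ and $v:=P_{2s}w-P_{6s}w$. In terms of $h(s):=\phi(P_sw)$ we have shown that
\begin{equation}\label{eq:frullani}
h(2s)-h(4s)\le2\big(h(6s)-h(8s)\big)+C\rho_{P_{2s}w}(P_{2s}w-P_{6s}w).
\end{equation}
The function $h$ decreases continuously from $\phi(w)$ to $0$. Frullani's formula thus reads $\int_0^\infty(h(\alpha s)-h(\beta s))\frac{ds}s=\phi(w)\log\frac\beta\alpha$ for $0<\alpha<\beta$. Integrating \eqref{eq:frullani} we find
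\[
\phi(w)\log\tfrac98=\phi(w)\big(\log2-2\log\tfrac43\big)\le C\,I(w,w).\qedhere
\]
\end{proof}

\section{Boundedness of the functional calculus}\label{sec:calculus}

We can now prove our first main result.

\begin{theorem}\label{thm:calculus}
Let $\M$ be a von Neumann algebra, $1<p<\infty$ and $\frac\pi2<\theta<\pi$. If $-A$ generates a strongly continuous semigroup of $2$-contractions on $L^p(\M)$, then
\[
\|f(A)\|\le C_{p,\theta}\|f\|_\infty\qquad\hbox{for all }f\in H^\infty_0(\Sigma_\theta),
\]
where $C_{p,\theta}$ depends only on $p$ and $\theta$. If the semigroup is completely contractive, then the calculus is completely bounded, i.e., the same estimate holds for $\Id_n\otimes f(A)$ on $L^p(M_n(\M))$ for all $n$.
\end{theorem}

\begin{proof}
Let first $p>2$. Take $\|f\|_\infty\le1$ and $x\in\mathsf D(A)$, and put $y:=f(A)x\in\mathsf D(A)$. We have to show that $\phi(y)\lesssim\phi(x)$. Since $f(A)\Pi=\Pi f(A)=0$, we may replace $x$ by $x-\Pi x$ and assume that $\Pi x=\Pi y=0$.

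By hypothesis, Section~\ref{sec:dissipation} applies to the semigroup $(\Id_2\otimes T_t)_{t\ge0}$ on $L^p(M_2(\M))$. We keep the symbols $A$, $P_s$ and $I$ for this semigroup. For $\lambda\ge1$ consider
\[
w_\lambda:=\begin{pmatrix}y&\lambda x\\ \lambda x&0\end{pmatrix},\qquad
\hat y:=\begin{pmatrix}y&0\\0&0\end{pmatrix},\qquad\hbox{so that}\qquad
f(A)w_\lambda=\begin{pmatrix}f(A)y&\lambda y\\ \lambda y&0\end{pmatrix}.
\]

Step 1) We claim that
\begin{equation}\label{eq:gain}
I(w_\lambda,w_1)\lesssim\lambda^{-2}\phi(w_\lambda),\qquad\lambda\ge1.
\end{equation}
Any two matrices of the form $b=\left(\begin{smallmatrix}e'&e\\e&0\end{smallmatrix}\right)$ and $b_0=\left(\begin{smallmatrix}e&0\\0&0\end{smallmatrix}\right)$ satisfy $b_0^*b_0\le b^*b$ and $b_0b_0^*\le bb^*$, as one sees from the second row and the second column of $b$. Hence $\rho_u(b_0)\le\rho_u(b)$ for every base point $u$. Since $P_s$ acts entrywise, this implies
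\[
I(w_\lambda,\lambda\hat y)\le I(w_\lambda,f(A)w_\lambda).
\]
Now $w_1=\lambda^{-1}w_\lambda+(1-\lambda^{-1})\hat y$. By \eqref{eq:scaling},
\[
I(w_\lambda,w_1)\lesssim\lambda^{-2}\big(I(w_\lambda,w_\lambda)+I(w_\lambda,\lambda\hat y)\big),
\]
and \eqref{eq:gain} follows from Proposition~\ref{prop:square}.(1).

Step 2) For each $s$, the matrices $P_{2s}w_\lambda$ form a pencil as in Lemma~\ref{lem:pencil}. We use Proposition~\ref{prop:square}.(2), then Lemma~\ref{lem:pencil} under the integral sign, and then \eqref{eq:gain}. For every $\Lambda\ge1$ this gives
\[
\phi(y)\le\phi(w_1)\lesssim I(w_1,w_1)\lesssim\Lambda^{2-2\gamma}\sum_{j=1}^{m+2}I(w_{j\Lambda},w_1)\lesssim\Lambda^{-2\gamma}\sum_{j=1}^{m+2}\phi(w_{j\Lambda}).
\]
By the triangle inequality,
\[
\phi(y)\le C\Lambda^{-2\gamma}\big(\phi(y)+\Lambda^p\phi(x)\big),
\]
where $C$ depends only on $p$ and $\theta$. Because $\gamma>0$, we can fix $\Lambda$ with $C\Lambda^{-2\gamma}\le\frac12$. Then $\phi(y)\le\Lambda^p\phi(x)$, which settles the case $p>2$.

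Step 3) For $p=2$ the estimate is von Neumann's inequality. For $p<2$, the adjoint semigroup on $L^{p'}(\M)$ is strongly continuous by reflexivity. It is $2$-contractive because $(\Id_2\otimes T_t)^*=\Id_2\otimes T_t^*$ under the trace duality. The estimate follows from $f(A)^*=f(A^*)$.

Finally, if $T_t$ is completely contractive, then $\Id_n\otimes T_t$ is $2$-contractive on $L^p(M_n(\M))$. As $C_{p,\theta}$ does not depend on the algebra, the last assertion follows.
\end{proof}

\begin{rem}\label{rem:scope}
1) For $p>2$, the arguments of Sections~\ref{sec:dissipation} and~\ref{sec:calculus} apply without change to semigroups that are defined only on a closed subspace of $L^p(\M)$. By duality, the theorem holds on quotients of $L^p(\M)$ if $p<2$.

2) For the same reason, if $p>2$ it suffices that $\Id_2\otimes T_t$ be contractive on the subspace of Hankel matrices $\left(\begin{smallmatrix}a&c\\c&0\end{smallmatrix}\right)$.

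3) The theorem applies to $A=\Id-S$ for every $2$-contraction $S$ of $L^p(\M)$, whether or not $S$ has a dilation.
\end{rem}

\begin{ex}\label{ex:projections}
Let $Q_1,\ldots,Q_n$ be $2$-contractive projections on $L^p(\M)$, $1<p<\infty$, with $Q_jQ_k=Q_{\min\{j,k\}}$, and let $Q_0:=0$. Then
\[
\Big\|\sum_{k=1}^n\alpha_k(Q_k-Q_{k-1})\Big\|\le C_p\max_k|\alpha_k|,\qquad\alpha_1,\ldots,\alpha_n\in\C.
\]
This extends the unconditionality of martingale differences \cite{PX97}. Indeed, let $N\ge2$, $a_0:=0$, $a_k:=N^k$ for $k\ge1$, and $A:=\sum_{k=0}^n(a_{k+1}-a_k)(\Id-Q_k)$. The operator $e^{-tA}$ is a product of convex combinations of $\Id$ and $Q_k$, and $A$ acts as $a_k$ on the range of $Q_k-Q_{k-1}$ and as $a_{n+1}$ on $\ker Q_n$. The functions
\[
f_N(z):=\sum_{k=1}^n\alpha_k\frac{4a_kz}{(a_k+z)^2}
\]
are bounded on $\Sigma_{3\pi/4}$ by an absolute constant times $\max_k|\alpha_k|$, and $f_N(A)$ tends to the sum in question as $N\to\infty$.
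\end{ex}

\section{$R$-sectoriality and maximal regularity}\label{sec:maxreg}

We now return to semigroups that are merely contractive. Let $(\eps_k)$ be independent random signs. For a random element $V$ of $L^p(\M)$ we write $\|V\|:=(\E\,\phi(V))^{1/p}$. A set $\mathcal S$ of operators is \emph{$R$-bounded} if
\[
\Big\|\sum_k\eps_kS_kv_k\Big\|\le C\Big\|\sum_k\eps_kv_k\Big\|
\]
for all finite families $S_k\in\mathcal S$ and $v_k\in L^p(\M)$; the least such $C$ is its \emph{$R$-bound}. We say that $A$ is \emph{$R$-sectorial of angle $\omega$} if its spectrum lies in $\overline{\Sigma_\omega}$ and the set
\[
\mathcal R_\vartheta(A):=\{\zeta(\zeta-A)^{-1}:\zeta\ne0,\ \vartheta\le|\arg\zeta|\le\pi\}
\]
is $R$-bounded for every $\vartheta\in(\omega,\pi)$.

\subsection{Random sums}

Lemma~\ref{lem:pencil} is of no use without the hypothesis on matrices. However, the base points will now form a martingale, and this allows us to control their weights directly.

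\begin{lemma}\label{lem:martingale}
Let $x_1,\ldots,x_n,v_1,\ldots,v_n\in L^p(\M)$, $G_k:=\sum_{j\le k}\eps_jx_j$ and $V:=\sum_k\eps_kv_k$. Then
\[
\sum_{k=1}^n\E\,\rho_{G_{k-1}}(v_k)\lesssim\|G_n\|^r\|V\|^2+\|V\|^p.
\]
\end{lemma}

\begin{proof}
Iterating Clarkson's inequality gives $\sum_k\|v_k\|_p^p\le\|V\|^p$. Upon taking adjoints, it is thus enough to estimate $\sum_k\E\,\tau(|G_{k-1}|^rv_k^*v_k)$. We do so in the finite case, in the algebra $L^\infty(\{\pm1\}^n)\otimes\M$. Let $\E_k$ be the conditional expectation with respect to $\eps_1,\ldots,\eps_k$, and let $\eta_{j,k}:=\pi_j(G_{k-1})v_k^*$. We claim that
\begin{equation}\label{eq:rows}
\Big\|\Big(\sum_k\eta_{j,k}\eta_{j,k}^*\Big)^{1/2}\Big\|_{p/(j+1)}\lesssim\|G_n\|^j\|V\|,\qquad0\le j\le m.
\end{equation}
For $j=0$ this holds because $\sum_kv_k^*v_k=\E(V^*V)$. According to the parity of $j$, the element $\eta_{j+1,k}$ equals $\E_{k-1}(G_n\eta_{j,k})$ or $\E_{k-1}(G_n^*\eta_{j,k})$. The induction step therefore follows from Proposition~\ref{prop:martingale}.(1) and H\"older's inequality.

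By Proposition~\ref{prop:martingale}.(2) there is $W\ge0$ with $\|W\|_{p/2}\lesssim\|G_n\|^2$ and
\[
|G_k^\sharp|^2\le\E_k|G_n^\sharp|^2\le W\qquad\hbox{for all }k.
\]
Then $|G_k^\sharp|^{2\gamma}\le W^\gamma$. By \eqref{eq:words}, H\"older's inequality and \eqref{eq:rows},
\[
\sum_k\E\,\tau(|G_{k-1}|^rv_k^*v_k)\le\E\,\tau\Big(W^\gamma\sum_k\eta_{m,k}\eta_{m,k}^*\Big)\lesssim\|G_n\|^{2\gamma+2m}\|V\|^2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:dyadic}
In the setting of Section~\ref{sec:dissipation}, let $g\in\G$, $s_0>0$ and $s_k:=2^{-k}s_0$. Then for all $v_1,\ldots,v_n\in L^p(\M)$
\[
\Big\|\sum_{k=1}^n\eps_kP_{s_k}g(s_k^2A)v_k\Big\|\lesssim\|g\|_\G\Big\|\sum_{k=1}^n\eps_kv_k\Big\|.
\]
\end{prop}

\begin{proof}
We may assume that $\|g\|_\G\le1$ and $v_k\in\mathsf D(A)$. Put $y_k:=g(s_k^2A)v_k$ and define random elements of $\mathsf D(A)$ by $H_0:=0$ and
\[
U_k:=P_{s_k}H_{k-1},\qquad H_k:=U_k+\eps_ky_k.
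\]
Since $2s_k=s_{k-1}$, induction shows that
\[
G_k:=P_{s_k}H_k=\sum_{j\le k}\eps_jP_{s_j}y_j.
\]
Thus $G_n$ is the sum that we have to estimate. Let $\delta_k:=\phi(H_{k-1})-\phi(U_k)\ge0$. As $\eps_k$ is independent of $U_k$, we have $\E\,\phi(H_k)-\E\,\phi(U_k)=\E\,D(U_k,\eps_ky_k)$. Summing over $k$ and using Lemma~\ref{lem:taylor} we obtain
\begin{equation}\label{eq:balance}
\E\,\phi(H_n)+\sum_k\E\,\delta_k\lesssim\sum_k\E\,\rho_{U_k}(y_k).
\end{equation}

Let $0<\sigma<s_k$ and $u:=P_\sigma H_{k-1}$. Then $U_k=P_{s_k-\sigma}u$ and $G_{k-1}=P_{2s_k-\sigma}u$. By \eqref{eq:base} and Lemma~\ref{lem:local}.(1), moving the base point between $u$ and either of these two elements costs at most a multiple of $s_k\En(u)$. Together with Lemma~\ref{lem:local}.(3) this gives, for all $\lambda\ge1$,
\[
\rho_{U_k}(\lambda y_k)\lesssim\rho_u(\lambda y_k)+s_k\En(u)\lesssim\rho_u(\lambda v_k)+s_k\En(u)\lesssim\rho_{G_{k-1}}(\lambda v_k)+s_k\En(u).
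\]
By \eqref{eq:energy}, the mean of $s_k\En(u)$ over $\sigma\in(0,s_k)$ is $\delta_k$. Hence, by \eqref{eq:scaling},
\[
\rho_{U_k}(y_k)\lesssim\lambda^r\rho_{G_{k-1}}(v_k)+\lambda^{-2}\delta_k.
\]
We insert this into \eqref{eq:balance} and fix $\lambda$, depending only on $p$ and $\theta$, so large that the terms $\delta_k$ are absorbed by the left-hand side. With $V:=\sum_k\eps_kv_k$, Lemma~\ref{lem:martingale} now yields
\[
\|G_n\|^p\le\E\,\phi(H_n)\lesssim\sum_k\E\,\rho_{G_{k-1}}(v_k)\lesssim\|G_n\|^{p-2}\|V\|^2+\|V\|^p.
\]
Young's inequality gives $\|G_n\|\lesssim\|V\|$.
\end{proof}

\subsection{Resolvent estimates}

\begin{theorem}\label{thm:rsect}
Let $\M$ be a von Neumann algebra and $1<p<\infty$. If $-A$ generates a strongly continuous contraction semigroup on $L^p(\M)$, then $A$ is $R$-sectorial of angle $\frac\pi2$. For $\vartheta\in(\frac\pi2,\pi)$, the $R$-bound of $\mathcal R_\vartheta(A)$ is at most a constant depending only on $p$ and $\vartheta$.
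\end{theorem}

\begin{proof}
For $p=2$, bounded sets are $R$-bounded. By Proposition~\ref{prop:rbounded}.(2) we may thus assume that $p>2$. Let $\theta:=\frac12(\vartheta+\frac\pi2)$.

Step 1) Let $f$ be holomorphic on $\Sigma_\theta$, with a limit $f(0)$ at $0$ and
\begin{equation}\label{eq:class}
|f(z)-f(0)|\le M|z|^{1/2},\qquad|f(z)|\le M(1+|z|)^{-1}.
\end{equation}
We claim that $\{f(4^{-k}A):k\in\Z\}$ has $R$-bound $\lesssim M$. The function $\chi(z):=(1+2\sqrt z)e^{-2\sqrt z}$ belongs to $\G$ and is $1+O(|z|)$ near $0$. Put
\[
g_0(z):=e^{\sqrt z}\chi(z)f(z),\qquad g_j(z):=e^{\sqrt z}\big(\chi(z)-\chi(4z)\big)f(4^jz),\quad j\ge1.
\]
On $\Sigma_\theta$ we have $|e^{\sqrt z}(\chi(z)-\chi(4z))|\lesssim|z|e^{-c|z|^{1/2}}$ with $c=\cos(\theta/2)$, and $|f(4^jz)|\le M2^{-j}|z|^{-1/2}$. Hence $\|g_j\|_\G\lesssim2^{-j}M$ for $j\ge1$, and this is clear for $j=0$. Moreover, the sum
\[
\sum_{j=0}^Je^{-2^{-j}\sqrt z}g_j(4^{-j}z)=\chi(4^{-J}z)f(z)
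\]
telescopes, and $\chi(tA)\to\Id$ strongly as $t\to0$ by \eqref{eq:phillips}. It follows that
\[
f(4^{-k}A)=\sum_{j=0}^\infty P_{2^{-j-k}}\,g_j(4^{-j-k}A).
\]
We apply Proposition~\ref{prop:dyadic} for each $j$, with $k$ ranging over a finite interval of integers, and sum over $j$. In view of Proposition~\ref{prop:rbounded}.(1), this proves the claim.

Step 2) Let $K:=\{\zeta:1\le|\zeta|\le4,\ |\arg\zeta|\ge\vartheta\}$ and $f_\zeta(z):=\zeta/(\zeta-z)$. Then
\[
\mathcal R_\vartheta(A)=\{f_\zeta(4^{-k}A):\zeta\in K,\ k\in\Z\}.
\]
Let $3\epsilon$ be the distance from $K$ to $\Sigma_\theta$. The functions $f_\zeta$ satisfy \eqref{eq:class} with $M\lesssim1$ whenever $\zeta$ lies within distance $2\epsilon$ of $K$. For $\zeta_0\in K$ expand $f_\zeta=\sum_{l\ge0}(\zeta-\zeta_0)^lh_l$. By Cauchy's estimates, $h_l$ satisfies \eqref{eq:class} with $M\lesssim(2\epsilon)^{-l}$. Step 1 and Kahane's contraction principle show that
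\[
\{f_\zeta(4^{-k}A):|\zeta-\zeta_0|\le\epsilon,\ k\in\Z\}
\]
has $R$-bound $\lesssim\sum_l2^{-l}$. Finitely many such discs cover $K$, their number depending only on $\vartheta$.
\end{proof}

\begin{cor}\label{cor:maxreg}
Let $\M$ be a von Neumann algebra, $1<p<\infty$ and $0<\alpha\le\frac\pi2$. Let $-A$ generate an analytic semigroup on $L^p(\M)$ with $\|e^{-zA}\|\le1$ for all $z\in\Sigma_\alpha$. Then the following assertions hold.
\begin{enumerate}[(1)]
\item $A$ is $R$-sectorial of angle $\frac\pi2-\alpha$ and has maximal regularity.
\item If in addition $e^{-tA}$ is $2$-contractive for real $t\ge0$, then $A$ has a bounded $H^\infty(\Sigma_\theta)$-calculus for every $\theta\in(\frac\pi2-\alpha,\pi)$.
\end{enumerate}
\end{cor}

\begin{proof}
For $0<\beta<\alpha$ the operators $-e^{\pm i\beta}A$ generate contraction semigroups, and for small $\epsilon>0$
\[
\mathcal R_{\frac\pi2-\beta+\epsilon}(A)\subset\mathcal R_{\frac\pi2+\epsilon}(e^{i\beta}A)\cup\mathcal R_{\frac\pi2+\epsilon}(e^{-i\beta}A).
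\]
By Theorem~\ref{thm:rsect}, $A$ is $R$-sectorial of angle $\frac\pi2-\alpha$. The remaining assertions follow from Proposition~\ref{prop:rbounded}.(3) and (4), the latter in combination with Theorem~\ref{thm:calculus}.
\end{proof}

\begin{rem}
1) Let the projections in Example~\ref{ex:projections} be merely contractive. With $\mu_k:=N^{k+1/2}$ we have $\mu_k(\mu_k+A)^{-1}\to Q_k$ as $N\to\infty$. Hence every increasing sequence of contractive projections on $L^p(\M)$ is $R$-bounded, with a bound depending only on $p$.

2) We leave it open whether every contraction semigroup on $L^p(\M)$ has a bounded $H^\infty$-calculus. By Theorem~\ref{thm:rsect} and Proposition~\ref{prop:rbounded}.(4), such a semigroup has a bounded calculus either for every $\theta\in(\frac\pi2,\pi)$ or for none.
\end{rem}

\section{Appendix}\label{sec:app}

We collect here the known results used above. For H\"older's inequality, complex interpolation, uniform smoothness and the UMD property of $L^p(\M)$ we refer to \cite{PX03}. The same source contains Clarkson's inequality
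\[
\|x+y\|_p^p+\|x-y\|_p^p\ge2\big(\|x\|_p^p+\|y\|_p^p\big),\qquad p\ge2.
\]
For the continuity of $u\mapsto|u|^r$ from $L^p(\M)$ to $L^{p/r}(\M)$ see \cite{Ric15}.

Finitely many elements of $L^p(\M)$ are always supported in a $\sigma$-finite corner of $\M$. The passage to the finite case then rests on Haagerup's reduction theorem \cite[Theorems~2.1 and~3.1]{HJX10}, which is used in the same way in \cite{RX16}.

\begin{prop}\label{prop:reduction}
Every $\sigma$-finite von Neumann algebra $\M$ is contained in a von Neumann algebra $\mathcal N$ with a faithful normal state and an increasing sequence of finite subalgebras $\mathcal N_n$ such that the following holds: $\M$ and all $\mathcal N_n$ are ranges of state-preserving conditional expectations, and $\bigcup_nL^p(\mathcal N_n)$ is dense in $L^p(\mathcal N)$ for $p<\infty$.
\end{prop}

The resulting inclusions of $L^p$-spaces preserve products, adjoints, positive powers and $\tau$. So does the identification of $L^p(\mathcal N_n)$ with a tracial $L^p$-space, in which the bounded elements are dense.

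The next three inequalities are due to L\"owner and Heinz, to Hansen \cite{Han80}, and to Birman, Koplienko and Solomyak, respectively. For the last one in von Neumann algebras see \cite{Ric15}.

\begin{prop}\label{prop:operator}
Let $X,Y$ be positive elements of a von Neumann algebra with a finite trace, and let $0<\gamma\le1$.
\begin{enumerate}[(1)]
\item If $X\le Y$, then $X^\gamma\le Y^\gamma$.
\item If $\|k\|\le1$, then $k^*X^\gamma k\le(k^*Xk)^\gamma$.
\item If $s\ge1$, then $\|X^\gamma-Y^\gamma\|_s\le\|X-Y\|_{\gamma s}^\gamma$.
\end{enumerate}
\end{prop}

We also use the noncommutative versions of the inequalities of Stein \cite{PX97} and Doob \cite{Jun02}.

\begin{prop}\label{prop:martingale}
Let $(\E_k)$ be an increasing sequence of trace-preserving conditional expectations on a von Neumann algebra with a finite trace, and let $1<s<\infty$.
\begin{enumerate}[(1)]
\item $\|(\sum_k\E_k(\xi_k)\E_k(\xi_k)^*)^{1/2}\|_s\le C_s\|(\sum_k\xi_k\xi_k^*)^{1/2}\|_s$ for all finite sequences $(\xi_k)$ in $L^s$.
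\item For each positive $\xi\in L^s$ there is $W\in L^s$ with $\E_k\xi\le W$ for all $k$ and $\|W\|_s\le C_s\|\xi\|_s$.
\end{enumerate}
\end{prop}

Finally, assertions (1) and (2) below can be found in \cite[Chapter~8]{HNVW17}, while (3) is due to Weis \cite{Wei01a} and (4) to Kalton and Weis \cite[Proposition~5.1]{KW01}.

\begin{prop}\label{prop:rbounded}
On $L^p(\M)$, $1<p<\infty$, the following assertions hold.
\begin{enumerate}[(1)]
\item In the definition of $R$-boundedness it suffices to consider pairwise distinct operators $S_k$.
\item A set of operators is $R$-bounded if and only if the set of adjoints is, and the two $R$-bounds are comparable with constants depending only on $p$.
\item If $-A$ generates a bounded, strongly continuous semigroup and $A$ is $R$-sectorial of angle less than $\frac\pi2$, then $A$ has maximal regularity.
\item If $A$ is $R$-sectorial of angle $\omega$ and has a bounded $H^\infty(\Sigma_\theta)$-calculus for some $\theta<\pi$, then it has one for every $\theta\in(\omega,\pi)$.
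\end{enumerate}
\end{prop}

\end{document}
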